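\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Ground states of convex domains]{The shape of the ground state of a convex domain in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the first Dirichlet eigenfunction $\varphi$ of an arbitrary bounded convex domain in $\R^n$ in terms of the eigenvalues of its sections. A sharp dimension-free inequality gives the kinetic energy of $\varphi$ in every direction within a factor $3$. From it we determine the level sets of $\varphi$ and the fundamental gap, up to constants depending only on $n$. We also show that a Schr\"odinger operator in fewer variables gives the lowest eigenvalue of an elongated domain with an error negligible in comparison with the gap, uniformly in the domain. Results of this kind were obtained for $n=2$ by Jerison and by Grieser and Jerison.
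\end{abstract}

\maketitle

{\bf AMS 2020 Mathematics Subject Classification:} 35P15, 35J25, 52A40, 81Q10\\

{\bf Keywords:} convex domain, Dirichlet Laplacian, ground state, level sets, fundamental gap, Born--Oppenheimer approximation

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded convex domain, $\lambda_1<\lambda_2\le\dots$ its Dirichlet eigenvalues, and $\varphi>0$ its normalized ground state. Brascamp and Lieb \cite{bl} proved that $\varphi$ is log-concave, so its superlevel sets are convex. They need not resemble $\Omega$. In a rectangle of width $1$ and length $N$ the ground state is spread over a length of order $N$, whereas in a triangle of the same dimensions it is spread over a length of order $N^{1/3}$.

For $n=2$ the matter was settled by Jerison \cite{j} and by Grieser and Jerison \cite{gj1,gj2}. They showed, with constants independent of $\Omega$, that $\lambda_1$ and the shape of $\varphi$ are governed by the operator $-d^2/dx^2+\pi^2/h(x)^2$, where $h(x)$ is the length of the section of $\Omega$ at the point $x$ of a suitable axis.

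To our knowledge, the corresponding problem for $n\ge3$ has remained open. Asymptotic expansions exist for a fixed domain which is squeezed in one direction \cite{fs,bf}, but they are not uniform in the domain. As a step towards $n=3$, Beck \cite{b1} determined the level sets of the ground state for a class of Schr\"odinger operators in the plane. In \cite{b2} he bounded from below, for all $n$, the volume occupied by $\varphi$ in terms of the John ellipsoid of $\Omega$. The example above shows that no two-sided bound of that form is possible. The new difficulty for $n\ge3$ is that the sections of $\Omega$ may be elongated too, so that $\varphi$ has several unrelated length scales.

For a subspace $E\subset\R^n$ with $0<\dim E<n$, let $V_E(x)$, $x\in E$, be the lowest Dirichlet eigenvalue of the section $\Omega\cap(x+E^\perp)$, and put $h_E:=-\Delta_x+V_E$. For a unit vector $e$, let $\sigma_e:=\inf V_{\R e}$ be the infimum of the eigenvalues of the hyperplane sections orthogonal to $e$. Our results can be summed up as follows.

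\begin{theorem}\label{main}
Let $\Omega\subset\R^n$, $n\ge2$, be any bounded convex domain.\\
{\rm (i)} For every unit vector $e$,
$$
\tfrac13(\lambda_1-\sigma_e)\le\int_\Omega(e\cdot\nabla\varphi)^2\le\lambda_1-\sigma_e .
$$
Both constants are optimal.\\
{\rm (ii)} Up to factors depending only on $n$, the longest chord of the set $\{\varphi>\frac12\max\varphi\}$ parallel to $e$ has length $(\lambda_1-\sigma_e)^{-1/2}$, and $\lambda_2-\lambda_1$ equals $\lambda_1-\sup_e\sigma_e$.\\
{\rm (iii)} Let $\mu^*$ be the supremum over $E$ of the lowest eigenvalue of $h_E$. Then $0\le\lambda_1-\mu^*=o(\lambda_2-\lambda_1)$, uniformly in $\Omega$, as the ratio of the diameter to the inradius tends to infinity.
\end{theorem}

By (iii), for elongated domains we may replace $\lambda_1$ by $\mu^*$ in the expressions $\lambda_1-\sigma_e$. The level sets and the gap are then given by eigenvalue problems in fewer than $n$ variables. The three parts are proved, in more detailed form, as Theorem \ref{t1}, Theorem \ref{t2} and Corollary \ref{c1}. The last one follows from Theorem \ref{t3}, which also approximates $\varphi$ and the higher eigenvalues. In contrast with the planar theory, we obtain no rate of convergence in (iii), and we do not treat nodal sets.

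Our basic inequality is proved by comparing the Legendre transforms of the logarithms of two ground states. This device comes from Colesanti's work \cite{c} on the Brunn--Minkowski inequality for $\lambda_1$. The infinitesimal form of our inequality is the convexity of $t\mapsto\lambda_1(e^{tA}\Omega)$ for symmetric matrices $A$. We do not claim that property as new. For centrally symmetric $\Omega$ it follows from the (B)-theorem of \cite{cfm}, and we understand that Faifman and Polterovich have recently obtained it for all convex bodies. The idea of controlling derivatives of $\varphi$ by eigenvalue estimates appears in \cite{b1,b2}.

Section 2 fixes the notation and lists the facts on log-concave functions which we use. In Section 3 we estimate the kinetic energy of $\varphi$ in terms of the sections. Section 4 contains the results on the level sets, the gap and the operator $h_E$.

\section{Definitions and preliminary results}

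All functions are real-valued, $\|\cdot\|$ is the $L^2$ norm, and functions in $H^1_0$ are extended by zero. Set
$$
g:=\lambda_2-\lambda_1,\qquad J:=\int_\Omega\nabla\varphi\otimes\nabla\varphi,\qquad J[v]:=\langle Jv,v\rangle,
$$
and let $\Sigma$ be the covariance matrix of the probability measure $\varphi^2dz$. Thus $\tr J=\lambda_1$. Introduce the non-negative form
$$
\q[f]:=\|\nabla f\|^2-\lambda_1\|f\|^2,\qquad f\in H_0^1(\Omega).
$$
If $u$ is Lipschitz and $f$ is in the domain of the Dirichlet Laplacian, then
\begin{equation}\label{ims}
\q[uf]=\|f\nabla u\|^2+\langle u^2f,(-\Delta-\lambda_1)f\rangle .
\end{equation}
In particular, $\q[u\varphi]=\|\varphi\nabla u\|^2$. We have
\begin{equation}\label{gap}
J\ge\tfrac14\Sigma^{-1},\qquad c_n\|\Sigma\|^{-1}\le g\le\|\Sigma\|^{-1},
\end{equation}
where $\|\Sigma\|$ is the operator norm. The first inequality is the uncertainty principle. The second is the Poincar\'e inequality for log-concave measures \cite{kls,bo}. The third follows by taking $u$ affine.

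Let $E$ be a subspace of dimension $k\in[1,n-1]$. We write $z=(x,y)$ with $x\in E$, $y\in E^\perp$, and $\Omega_x:=\{y\,|\,(x,y)\in\Omega\}$. Let $H_x$ be the Dirichlet Laplacian in $\Omega_x$, with lowest eigenvalue $V_E(x)$, normalized ground state $\psi_x>0$, and heat kernel $p^x_\tau(y,y')$. If $\Omega_x=\emptyset$, we put $V_E(x)=+\infty$. Set
$$
\sigma_E:=\inf V_E,\qquad T_E:=\|\nabla_x\varphi\|^2 .
$$
The operator $h_E=-\Delta_x+V_E$ is the Friedrichs extension from the smooth functions compactly supported in the projection of $\Omega$ on $E$. Denote its eigenvalues by $\mu_j(E)$ and its normalized ground state by $a_E>0$. Using the trial functions $x\mapsto\|f(x,\cdot)\|$, $f\in C_0^\infty(\Omega)$, we see that $\mu_1(E)\le\lambda_1$.

The kernel $p^x_\tau(y,y')$ is log-concave jointly in $(x,y,y')$, and $V_E$ is convex. This is the argument of \cite[Section 6]{bl}. By the Trotter formula, the kernel is a limit of integrals of products of Gaussians and of factors ${\bf 1}_\Omega(x,y_i)$, and marginals of log-concave functions are log-concave.

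\begin{lemma}\label{lc}
{\rm (i)} Let $f$ be a log-concave probability density on $\R^N$ with barycenter $0$ and covariance between $\Lambda^{-1}I$ and $\Lambda I$. Then $f\ge c$ on $\{|\zeta|\le c\}$ and $f\le Ce^{-c|\zeta|}$, where $c,C>0$ depend only on $N$ and $\Lambda$.\\
{\rm (ii)} Let $U_m:\R^N\to(-\infty,+\infty]$ be convex, uniformly bounded below on bounded sets, and uniformly bounded above on some ball. Then there are a subsequence, an open convex set $\cO$ and a convex function $U:\cO\to\R$ with the following properties: $U_m\to U$ locally uniformly in $\cO$, $\nabla U_m\to\nabla U$ a.e. in $\cO$, and $U_m\to+\infty$ locally uniformly outside $\overline\cO$. If the sublevel sets of $U$ are bounded, then $U_m\ge c|\zeta|-C$ for large $m$.\\
{\rm (iii)} Let log-concave functions $f_m$ converge in the sense of distributions to $f\in L^1(\R^N)$, $f\ne0$. Then $f$ has a log-concave version, $f_m\to f$ locally uniformly off the boundary of its support, and $f_m\le Ce^{-c|\zeta|}$ for large $m$.\\
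{\rm (iv)} Let $P\subset\R^k$ be open and convex. Let $f$ be log-concave on $P\times\R^d$, with $\int f(x,\eta)\,d\eta=1$ for all $x\in P$. Then the functions $f(x,\cdot)$ are a.e. translates of one another, and their barycenter is an affine function of $x$.
\end{lemma}

\begin{proof}
For (i) see \cite[Section 5]{lv}, and for (ii) see \cite[Chapter 7]{rw} and \cite[Theorem 24.5]{r}. Part (iv) is Dubuc's description \cite{d} of the equality case in the Pr\'ekopa--Leindler inequality.

To prove (iii), take small balls around $N+1$ affinely independent points of the support of $f$. For large $m$ each of them contains a point where $f_m\ge c$. Hence $f_m\ge c$ on a fixed ball. A large value of $f_m$ at some point would then make $f_m$ large on a part of the cone joining this point to the ball. Since the local integrals of $f_m$ are bounded, the $f_m$ are locally uniformly bounded. It remains to apply (ii) to $-\ln f_m$.
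\end{proof}

\section{Estimates of the kinetic energy in terms of the eigenvalues of sections}

\begin{pr}\label{p1}
Let $n\ge1$, and let $M$ be a symmetric non-negative $n\times n$ matrix. Then
\begin{equation}\label{key}
\|M\nabla f\|^2\ge\tr\big((4M-M^2-2I)J\big)\,\|f\|^2,\qquad f\in H_0^1(\Omega).
\end{equation}
\end{pr}

\begin{proof}
By continuity we may assume that $M$ is invertible and $f\in C_0^\infty(\Omega)$. If smooth convex domains increase to $\Omega$, their ground states tend to $\varphi$ in $H_0^1(\Omega)$. So we may also assume that $\partial\Omega$ is smooth.

Let $\tilde\lambda$ and $\tilde\varphi>0$ be the lowest Dirichlet eigenvalue and the ground state of $-\tr(M^2D^2)$ in $\Omega$. We have to bound $\tilde\lambda$ from below. A linear change of variables turns this operator into the Laplacian. Hence $w:=-\ln\varphi$ and $\tilde w:=-\ln\tilde\varphi$ are both convex. They satisfy
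\begin{equation}\label{ric}
\Delta w-|\nabla w|^2=\lambda_1,\qquad \tr(M^2D^2\tilde w)-|M\nabla\tilde w|^2=\tilde\lambda,
\end{equation}
and $w-\tilde w$ is bounded by Hopf's lemma. Put
$$
A:=D^2w,\qquad L:=\Delta-2\nabla w\cdot\nabla=\varphi^{-2}\,{\rm div}\,\varphi^2\nabla .
$$
Differentiation of \eqref{ric} gives $L\partial_jw=0$. Since $\varphi^2A=\nabla\varphi\otimes\nabla\varphi-\varphi D^2\varphi$, we also have
\begin{equation}\label{hess}
\int_\Omega A\,\varphi^2=2J .
\end{equation}

Fix $\varepsilon\in(0,1)$ and set $v:=\tilde w+\varepsilon|z|^2/2$. This function is strongly convex and tends to $+\infty$ at $\partial\Omega$. Therefore $\nabla v:\Omega\to\R^n$ is a diffeomorphism, and the Legendre transform $v^*$ is smooth. Define
$$
S:=(\nabla v)^{-1}\circ\nabla w:\Omega\to\Omega,\qquad B:=(D^2v)\circ S,
$$
$$
G:=v^*(\nabla w)-z\cdot\nabla w+w=(v^*-w^*)(\nabla w).
$$
The function $G$ is smooth in $\Omega$. It is bounded, because $|v^*-w^*|\le\sup|v-w|$. We have $\nabla G=A(S-z)$ and $DS=B^{-1}A$. Together with $L\partial_jw=0$, this yields
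$$
LG=\tr(AB^{-1}A)-\tr A .
$$
Expanding the squared Hilbert--Schmidt norm of $B^{1/2}M-B^{-1/2}A$, we get
$$
\tr(AB^{-1}A)\ge2\tr(MA)-\tr(M^2B).
$$
The second equation in \eqref{ric}, evaluated at the point $S(z)$, gives
$$
\tr(M^2B)=\tilde\lambda+|M(\nabla w-\varepsilon S)|^2+\varepsilon\tr M^2 .
$$
Consequently, with $C$ independent of $\varepsilon$,
\begin{equation}\label{LG}
LG\ge2\tr(MA)-\tr A-|M\nabla w|^2-\tilde\lambda-C\varepsilon(1+|\nabla w|).
\end{equation}
The right-hand side is integrable against $\varphi^2$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_\delta:=\chi(\varphi/\delta)$. Then
$$
\Big|\int\chi_\delta\,(LG)\,\varphi^2\Big|=\Big|\int G\;{\rm div}(\varphi^2\nabla\chi_\delta)\Big|
\le C\sup|G|\int_{\{0<\varphi<2\delta\}}\big(|\nabla\varphi|^2+\lambda_1\varphi^2\big),
$$
which tends to $0$ with $\delta$. Multiply \eqref{LG} by $\chi_\delta\varphi^2$, integrate, and let first $\delta$ and then $\varepsilon$ tend to $0$. By \eqref{hess} we obtain $\tilde\lambda\ge4\tr(MJ)-2\tr J-\tr(M^2J)$.
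\end{proof}

Let $e$ be a unit vector and $\partial_e:=e\cdot\nabla$. The choices $M=I-e\otimes e$ and $M=I+e\otimes e$ in \eqref{key} give
\begin{equation}\label{up}
\|\partial_ef\|^2\le\q[f]+3J[e]\,\|f\|^2,
\end{equation}
\begin{equation}\label{down}
J[e]\,\|f\|^2\le\q[f]+3\|\partial_ef\|^2 .
\end{equation}
Thus a normalized state with $\q[f]$ much smaller than $J[e]$ has a kinetic energy in the direction $e$ comparable to that of $\varphi$.

\begin{theorem}\label{t1}
For every subspace $E$ with $0<\dim E<n$ we have
$$
T_E\le\lambda_1-\sigma_E\le3T_E .
$$
\end{theorem}

\begin{proof}
The first inequality holds because $\lambda_1=T_E+\|\nabla_y\varphi\|^2\ge T_E+\sigma_E$. For the second, let $M$ be the orthogonal projection on $E^\perp$. Then \eqref{key} reads $\|\nabla_yf\|^2\ge(\lambda_1-3T_E)\|f\|^2$. Take $f=\chi(x)\psi(y)$, with $\psi\in C_0^\infty(\Omega_{x_0})$ and $\chi$ supported close to $x_0$. We get $V_E(x_0)\ge\lambda_1-3T_E$.
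\end{proof}

{\em Remark}: The first inequality is an equality when $\Omega$ is the product of a domain in $E$ and a domain in $E^\perp$. For the second, take $\Omega=\{|x|<N,\ 0<y<1-|x|/(2N)\}$, with $E$ the $x$-axis, and put $s=N^{-2}$. By \cite{fs}, $\lambda_1-\pi^2\sim cs^{1/3}$ as $s\downarrow0$. Since $\lambda_1$ is concave in $s$, these asymptotics can be differentiated. Hence $T_E=s\,d\lambda_1/ds\sim\frac13(\lambda_1-\sigma_E)$. Products with cubes give examples for every $n$.

\section{The shape of the ground state}

Choose Cartesian coordinates with origin at the barycenter of $\varphi^2$. Given $\ell_1\ge\dots\ge\ell_n>0$, put
\begin{equation}\label{scale}
\Phi(\zeta):=(\ell_1\cdots\ell_n)^{1/2}\varphi(\ell_1\zeta_1,\dots,\ell_n\zeta_n).
\end{equation}
Let ${\mathcal N}_\Lambda$ be the set of all such functions, for all $\Omega$ and all choices of coordinates and scales, for which the covariance of $\Phi^2$ lies between $\Lambda^{-1}I$ and $\Lambda I$. In Subsection 4.1 we show that ${\mathcal N}_\Lambda$ is bounded in $H^1(\R^n)$, which gives the two-sided estimates. In Subsection 4.2 we show that it is precompact, and identify the limits.

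\subsection{Level sets and the fundamental gap}

\begin{pr}\label{p2}
If $\Phi\in{\mathcal N}_\Lambda$, then $\|\partial_j\Phi\|+\|\zeta_j\partial_j\Phi\|\le C(n,\Lambda)$ for $j=1,\dots,n$.
\end{pr}

\begin{proof}
We argue by downward induction on $j$. Write $\zeta'=(\zeta_1,\dots,\zeta_j)$, $\zeta''=(\zeta_{j+1},\dots,\zeta_n)$ and $t_j:=\|\partial_j\Phi\|^2=\ell_j^2J[e_j]$. Let $u$ be a Lipschitz function of $\zeta'$ only. Apply \eqref{up} and \eqref{down} to $u\varphi$ and multiply by $\ell_j^2$. Since $\ell_j\le\ell_i$ for $i\le j$, \eqref{ims} gives
\begin{equation}\label{up1}
\|\partial_j(u\Phi)\|^2\le\|\Phi\nabla u\|^2+3t_j\|u\Phi\|^2,
\end{equation}
\begin{equation}\label{down1}
t_j\|u\Phi\|^2\le\|\Phi\nabla u\|^2+3\|\partial_j(u\Phi)\|^2 .
\end{equation}

By Lemma \ref{lc} (i), the convex function $U=-\ln\Phi$ satisfies $U\ge-C$ everywhere, and $U\le C$ on a ball $\{|\zeta|\le2r\}$. If $\Phi(\zeta)>0$ and $|\zeta'|\le r$, then
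$$
C\ge U(\zeta'\pm re_j,0)\ge U(\zeta)\pm r\partial_jU(\zeta)-\zeta''\cdot\nabla_{\zeta''}U(\zeta).
$$
Therefore
\begin{equation}\label{bulk}
r|\partial_j\Phi|\le C\Phi+\sum_{i>j}|\zeta_i\partial_i\Phi|\qquad\text{for }|\zeta'|\le r .
\end{equation}
The right-hand side is bounded in $L^2$ by the induction hypothesis; for $j=n$ the sum is empty. Now \eqref{down1} with $u=(r-|\zeta'|)_+$ gives $t_j\le C$. Finally, integration by parts shows that $\|\zeta_j\partial_j\Phi\|=\|\partial_j(\zeta_j\Phi)\|$, and this is bounded by \eqref{up1} with $u=\zeta_j$.
\end{proof}

\begin{theorem}\label{t2}
Let $n\ge1$ and $\cE:=\{v\,|\,J[v]\le1\}$.\\
{\rm (i)} There is a constant $C=C(n)$ such that
$$
\tfrac14\Sigma^{-1}\le J\le C\Sigma^{-1},\qquad C^{-1}\min_{|e|=1}J[e]\le g\le4\min_{|e|=1}J[e],
$$
$$
C^{-1}(\det J)^{1/4}\le\max\varphi\le C(\det J)^{1/4}.
$$
{\rm (ii)} For $\theta\in(0,1)$ there are a constant $C=C(n,\theta)$ and a point $z_\theta$ such that
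$$
z_\theta+C^{-1}\cE\subset\{\varphi>\theta\max\varphi\}\subset z_\theta+C\cE .
$$
\end{theorem}

\begin{proof}
Choose the coordinates and scales so that $\Sigma={\rm diag}(\ell_j^2)$. Then $\Phi\in{\mathcal N}_1$, and Proposition \ref{p2} gives $J\le n\,{\rm diag}(J[e_j])\le C\Sigma^{-1}$. The rest of (i) follows from \eqref{gap} and Lemma \ref{lc} (i).

In the variables $\zeta$, the ellipsoid $\cE$ is therefore comparable to the unit ball. By Lemma \ref{lc} (i), the set $\{\Phi>\theta\max\Phi\}$ lies in a ball of radius $C(n,\theta)$. Let $\zeta_*$ be a maximum point of $\Phi$. By log-concavity, the same set contains $(1-t)\zeta_*+t\{|\zeta|\le c\}$ for a small $t=t(n,\theta)$.
\end{proof}

Theorems \ref{t1} and \ref{t2} prove parts (i) and (ii) of Theorem \ref{main}.

\subsection{Reduction to the operator $h_E$}

\begin{theorem}\label{t3}
Given $n\ge2$, $N\in{\mathbb N}$ and $\Lambda,\delta>0$, there is $\varepsilon>0$ with the following property. Let $\Omega\subset\R^n$ be a bounded convex domain and $E$ a subspace with $0<\dim E<n$. Assume that:
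\begin{itemize}
\item $T_E\le\Lambda g$;
\item $J[e]\ge g/\varepsilon$ for every unit vector $e\in E^\perp$.
\end{itemize}
{\rm (i)} Then $\|\varphi-a_E(x)\psi_x(y)\|\le\delta$, and
$$
\big|(\lambda_j-\lambda_1)-(\mu_j(E)-\mu_1(E))\big|\le\delta g,\qquad j\le N .
$$
{\rm (ii)} If moreover $E$ is spanned by eigenvectors of $J$, then $\lambda_1-\mu_1(E)\le\delta g$.
\end{theorem}

For the proof we need the following compactness property.

\begin{lemma}\label{comp}
The set ${\mathcal N}_\Lambda$ is precompact in $H^1(\R^n)$.
\end{lemma}

\begin{proof}
Let $\Phi_m\in{\mathcal N}_\Lambda$. By Lemma \ref{lc} and Proposition \ref{p2}, we may assume that $\Phi_m\to\Phi$ a.e. and weakly in $H^1$, with $\Phi_m\le Ce^{-c|\zeta|}$. We may also assume that $\nabla\Phi_m\to\nabla\Phi$ a.e. in the interior $\cO$ of $\{\Phi>0\}$. Put $\omega_j:=(1+\zeta_j^2)^{1/2}$. We show by downward induction that $\omega_j\partial_j\Phi_m\to\omega_j\partial_j\Phi$ in $L^2$.

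Let $Q$ be the projection of $\cO$ on the variables $\zeta'=(\zeta_1,\dots,\zeta_j)$. For each point of $Q$ there are $b\in\R^{n-j}$ and $r>0$ such that $\Phi_m(\zeta'\pm re_j,b)\ge c$ for nearby $\zeta'$ and large $m$. Hence, for compact $K\subset Q$, the proof of \eqref{bulk} gives
$$
|\partial_j\Phi_m|\le C_K\Big(\Phi_m+\sum_{i>j}\omega_i|\partial_i\Phi_m|\Big)\qquad\text{on }K\times\R^{n-j}.
$$
The right-hand side converges in $L^2$ to a function vanishing a.e. outside $\cO$. By dominated convergence, our claim holds on $K\times\R^{n-j}$.

It remains to control the complement. The function $p(\zeta'):=\omega_j\|\Phi(\zeta',\cdot)\|$ belongs to $H^1(\R^j)$ and vanishes a.e. outside the convex set $Q$. By Hardy's inequality, $p/{\rm dist}(\cdot,\partial Q)\in L^2(Q)$. So there are Lipschitz functions $0\le\chi_\nu\le1$, compactly supported in $Q$, such that $\chi_\nu\to1$ in $Q$ and $\|p\nabla\chi_\nu\|\to0$. For $u=\omega_j(1-\chi_\nu)$, inequality \eqref{up1} yields
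$$
\limsup_{m\to\infty}\|u\,\partial_j\Phi_m\|\le C\big(\|\Phi\nabla u\|+\|u\Phi\|\big).
$$
The right-hand side tends to $0$ as $\nu\to\infty$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Consider pairs $(\Omega_m,E_m)$ satisfying the assumptions with $\varepsilon_m\to0$. It suffices to prove that the quantities to be estimated tend to zero along a subsequence. We pass to subsequences freely, and omit the index $m$ from $\Omega$, $\lambda_j$, $J$, $\ell_j$, $H_x$ and $V=V_E$. We may assume that $g=1$ and $E=\R^k\times\{0\}$. Put $d=n-k$.

Choose the axes in $E^\perp$ so as to diagonalize the restriction of the form $J$. Set $\ell_j=1$ for $j\le k$, and $\ell_j=J[e_j]^{-1/2}$ for $j>k$, in non-increasing order. Then $\ell_{k+1}\to0$. For $v=(v',v'')\in E\oplus E^\perp$, \eqref{gap} and the first assumption give
$$
J[v]\ge\tfrac14|v|^2,\qquad \big|J[v]^{1/2}-J[v'']^{1/2}\big|\le\Lambda^{1/2}|v'| .
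$$
Hence $J$ is comparable to ${\rm diag}(\ell_j^{-2})$. By Theorem \ref{t2}, the functions $\Phi_m(x,\eta)$, $x\in\R^k$, $\eta\in\R^d$, defined by \eqref{scale} lie in a fixed set ${\mathcal N}_{\Lambda'}$. By Lemma \ref{comp}, $\Phi_m\to\Phi$ in $H^1$. Put $a(x):=\|\Phi(x,\cdot)\|$.

We regard $H_x$ as an operator in $L^2(d\eta)$. Let $\Psi_m(x,\cdot)$ be its normalized ground state, $\gamma_m(x)$ its fundamental gap, and $F^\tau_m(x,\eta,\eta')$ the kernel of $e^{-\tau(H_x-\lambda_1)}$. This kernel is jointly log-concave. Let $J^x$ be the matrix $J$ of the unscaled section $\Omega_x$.\\

{\em Step 1. The limit potential.} Set $W_m:=V-\lambda_1$, $\rho_m(x):=\|\Phi_m(x,\cdot)\|^2$, and let $s_m(x)\ge0$ be the value of the quadratic form of $H_x-V(x)$ on $\Phi_m(x,\cdot)$. Then
$$
T_E+\int W_m\rho_m+\int s_m=0 .
$$
By Theorem \ref{t1}, $W_m\ge-3\Lambda$. Thus $\int s_m\le C$ and $\int|W_m|\rho_m\le C$. Since $\rho_m\ge c$ near $0$, the convex functions $W_m$ are bounded near $0$. By Lemma \ref{lc} (ii), $W_m\to W$ in an open convex set $P\ni0$, and $W_m\to+\infty$ outside $\overline P$. It follows that $a=0$ a.e. outside $P$, $a\in H_0^1(P)$, and $\int|W|a^2<\infty$.\\

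{\em Step 2. The ground states of the sections are localized.} Let $B$ be a small ball around $0$ in $\R^k$. For $x\in B$ and a unit vector $e\in E^\perp$, the uncertainty principle and Lemma \ref{lc} (i) give $\|\partial_e\varphi(x,\cdot)\|^2\ge c\ell_{k+1}^{-2}$. On the other hand, \eqref{up} for $\Omega_x$ gives
$$
\|\partial_e\varphi(x,\cdot)\|^2\le s_m(x)+3J^x[e]\rho_m(x).
$$
We have $s_m\le\ell_{k+1}^{-1}$ outside a subset of $B$ of measure $O(\ell_{k+1})$. For such $x$ we get $J^x\ge c\ell_{k+1}^{-2}$. Theorem \ref{t2} for $\Omega_x$ then gives $\gamma_m(x)\ge c\ell_{k+1}^{-2}$, and consequently
$$
\|\rho_m(x)^{-1/2}\Phi_m(x,\cdot)-\Psi_m(x,\cdot)\|^2\le Cs_m(x)/\gamma_m(x)\le C\ell_{k+1}.
$$
The operators $e^{-\tau(H_x-\lambda_1)}$ have norm at most $e^{3\Lambda\tau}$. Hence, for each $\tau>0$,
$$
F_m^\tau(x,\eta,\eta')\to e^{-\tau W(x)}a(x)^{-2}\Phi(x,\eta)\Phi(x,\eta')
$$
weakly as measures on $B\times\R^{2d}$, against bounded test functions of compact support in $(\eta,\eta')$. Lemma \ref{lc} (iii), applied to ${\bf 1}_BF^\tau_m$, shows that $F^\tau_m\ge c$ near the origin and $F^\tau_m\le Ce^{-c(|\eta|+|\eta'|)}$ for $x\in B$. By log-concavity,
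$$
F_m^\tau(tx,t\eta,t\eta)\ge F_m^\tau(0,0,0)^{1-t}F_m^\tau(x,\eta,\eta)^t .
$$
Taking $t$ small, we extend the upper bound to $x$ in any bounded set:
\begin{equation}\label{diag}
F_m^\tau(x,\eta,\eta)\le Ce^{-c|\eta|}.
\end{equation}

From now on $K\subset P$ is compact and convex with non-empty interior, and constants may depend on $K$ and $\tau$. Since $e^{-\tau W_m}\Psi_m^2\le F_m^\tau(x,\eta,\eta)$, we have $\Psi_m^2\le Ce^{-c|\eta|}$ for $x\in K$. A probability density with this bound has covariance comparable to the identity. Theorem \ref{t2} for $\Omega_x$ therefore gives
\begin{equation}\label{sec}
\gamma_m(x)\ge c\ell_{k+1}^{-2},\qquad J^x[e_j]\le C\ell_j^{-2},\qquad x\in K,\quad j>k .
\end{equation}

{\em Step 3. The limit is a product.} Uniformly in $x\in K$,
\begin{equation}\label{trace}
\int\big|F_m^{2\tau}(x,\eta,\eta)-e^{-2\tau W_m}\Psi_m^2\big|\,d\eta\le e^{-\tau(W_m+\gamma_m)}\int F_m^\tau(x,\eta,\eta)\,d\eta\to0 .
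\end{equation}
By \eqref{diag} and Lemma \ref{lc} (ii), we may assume that $F_m^2(x,\eta,\eta)$ converges in $L^1(K\times\R^d)$ for every $K$. Then \eqref{trace} shows that $\Psi_m$ converges in $L^2(K\times\R^d)$ to a function $\Psi$. It also shows that $e^{-2\tau W}\Psi^2$ is log-concave for every $\tau>0$. Letting $\tau\downarrow0$, we find that $\Psi^2$ is log-concave on $P\times\R^d$. Its marginal is identically $1$, so Lemma \ref{lc} (iv) applies.

Since $\int_Ks_m/\gamma_m\to0$, we have $\Phi=a\Psi$. The barycenter of $\Phi^2$ is $0$. Altogether,
\begin{equation}\label{prod}
\Psi(x,\eta)=\psi(\eta-\Gamma x),\qquad \Phi(x,\eta)=a(x)\psi(\eta-\Gamma x),
\end{equation}
where $\Gamma$ is a $d\times k$ matrix, $\psi\in H^1(\R^d)$, and $\psi^2$ is a log-concave probability density with barycenter $0$. In particular, $\psi$ is continuous and positive near $0$. Put $\beta:=\|\Gamma^T\nabla\psi\|^2$.\\

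{\em Step 4. The equation for $a$.} We test the equation for $\varphi$ with the log-concave function
$$
\Theta_m(x,\eta):=F_m^2(x,\eta,\Gamma x).
$$
The left-hand side of \eqref{trace} is a trace norm, so $F_m^2\to e^{-2W}\Psi(x,\eta)\Psi(x,\eta')$ in $L^2(K\times\R^{2d})$. By Lemma \ref{lc} (iii), applied with a slightly larger $K$, for $x\in K$ we have
$$
\Theta_m\to\psi(0)e^{-2W}\Psi\ \text{ a.e.},\qquad \Theta_m\le Ce^{-c|\eta|},\qquad \Theta_m(x,\Gamma x)\ge c .
$$
Further, $\Theta_m(x,\cdot)=e^{-(H_x-\lambda_1)}F_m^1(x,\cdot,\Gamma x)$, and $\|F_m^1(x,\cdot,\Gamma x)\|^2=\Theta_m(x,\Gamma x)\le C$. By \eqref{sec} and the spectral theorem,
\begin{equation}\label{res}
\sup_{x\in K}\|(H_x-V(x))\Theta_m(x,\cdot)\|\to0 .
\end{equation}

Index the coordinates of $\eta$ by $j>k$, and let $t$ range over a bounded set. Apply \eqref{up} and \eqref{ims} in $\Omega_x$ to $(\eta_j-t)\Theta_m$. With norms in $L^2(d\eta)$, we obtain
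\begin{align*}
\|(\eta_j-t)\partial_j\Theta_m\|^2&=\|\partial_j((\eta_j-t)\Theta_m)\|^2\\
&\le\|\Theta_m\|^2+\ell_j^2\langle(\eta_j-t)^2\Theta_m,(H_x-V)\Theta_m\rangle\\
&\qquad+3\ell_j^2J^x[e_j]\,\|(\eta_j-t)\Theta_m\|^2 .
\end{align*}
This is bounded on $K$, by \eqref{sec} and \eqref{res}. Now repeat the proof of \eqref{bulk} for $\Theta_m$, comparing $(x,\eta)$ with the points $(x',\Gamma x')$, where $x'=x\pm re_i$, $i\le k$. It shows that $\nabla_x\Theta_m$ is bounded in $L^2(K\times\R^d)$.

Let $\chi$ be Lipschitz with compact support in $P$. Comparison with the heat kernel of a half-space shows that $\chi\Theta_m$ vanishes continuously on the boundary of the rescaled domain. Its gradient is square integrable, so it belongs to $H_0^1$. Hence
$$
\int\nabla_x\Phi_m\cdot\nabla_x(\chi\Theta_m)+\int\chi W_m\Phi_m\Theta_m+\int\chi\,\Phi_m\,(H_x-V)\Theta_m=0 .
$$
The last term tends to $0$ by \eqref{res}. In the first term, one factor converges strongly in $L^2$ and the other weakly. Choose $\chi=e^{2W}b/\psi(0)$ with $b\in C_0^\infty(P)$. Using \eqref{prod} and $\int\psi\nabla\psi=0$, we get in the limit
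$$
\int\big(\nabla a\cdot\nabla b+(W+\beta)ab\big)\,dx=0 .
$$

Thus $a\ge0$ is an eigenfunction of the Dirichlet operator $h:=-\Delta+W$ in $P$, with eigenvalue $-\beta$. So it is the ground state, and $a>0$ in $P$. The sublevel sets of $W$ are bounded. Otherwise the convex function $W$ would be non-increasing in some direction, and the translates of $a$ in that direction would also be ground states. By Lemma \ref{lc} (ii),
\begin{equation}\label{coer}
W_m\ge c|x|-C .
\end{equation}
Let $\nu_1=-\beta<\nu_2\le\dots$ be the eigenvalues of $h$, and $h[\cdot]$ its quadratic form.\\

{\em Step 5. Convergence of the spectra.} Suppose that $\|b_m\|=1$ and $\int(|\nabla b_m|^2+W_mb_m^2)\le C$. By \eqref{coer}, a subsequence converges in $L^2$. Its limit $b$ vanishes outside $P$, and the lower limit of the energies is at least $h[b]$. For fixed $b\in C_0^\infty(P)$ the energies tend to $h[b]$. The mini-max principle gives
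\begin{equation}\label{eff}
\mu_j(E)-\lambda_1\to\nu_j,\qquad a_E\to a\ \text{ in }L^2 .
\end{equation}

Next, let $f_m\in H_0^1(\Omega)$ be normalized, with $\q[f_m]\le C$. In the variables $(x,\eta)$,
$$
\q[f_m]=\|\nabla_xf_m\|^2+\int W_mf_m^2+\int\|(H_x-V)^{1/2}f_m(x,\cdot)\|^2dx .
$$
The preceding paragraph applies to the functions $x\mapsto\|f_m(x,\cdot)\|$. So the mass of $f_m$ outside $K\times\R^d$ is small when $K$ and $m$ are large. Put $b_m(x):=\int f_m(x,\eta)\psi(\eta-\Gamma x)\,d\eta$. This sequence is bounded in $H^1(\R^k)$, and $f_m-b_m\Psi\to0$ in $L^2(K\times\R^d)$ by \eqref{sec}. Hence a subsequence of $f_m$ converges in $L^2$ to a function $b\Psi$ with $b\in H^1_0(P)$, and
$$
\liminf\q[f_m]\ge\|\nabla_x(b\Psi)\|^2+\int Wb^2=h[b]+\beta\|b\|^2 .
$$
Conversely, for $b\in C_0^\infty(P)$ the functions $f_m=(b/a)\Phi_m$ tend to $b\Psi$. By \eqref{ims},
$$
\q[f_m]\to\int|\nabla(b/a)|^2a^2=h[b]+\beta\|b\|^2 .
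$$
By the mini-max principle, $\lambda_j-\lambda_1\to\nu_j-\nu_1$. Moreover, $a_E\Psi_m\to a\Psi=\Phi$ in $L^2$. Together with \eqref{eff}, this proves (i).

Under the assumption of (ii), $\int\nabla_\eta\Phi_m\otimes\nabla_x\Phi_m=0$. By the strong convergence in $H^1$ and \eqref{prod}, $(\int\nabla\psi\otimes\nabla\psi)\,\Gamma=0$. Hence $\Gamma=0$ and $\beta=0$, and (ii) follows from \eqref{eff}.
\end{proof}

\begin{cor}\label{c1}
Let $D$ and $R$ be the diameter and the inradius of $\Omega$, and $\mu^*:=\sup_E\mu_1(E)$. For $n\ge2$ and $\delta>0$ there is a number $N(n,\delta)$ such that
$$
0\le\lambda_1-\mu^*\le\delta g\qquad\text{whenever}\quad D/R\ge N(n,\delta).
$$
If $D/R\ge N(n,1/8)$, then $\frac12J[e]\le\mu^*-\sigma_e\le3J[e]$ for every unit vector $e$.
\end{cor}

\begin{proof}
We first check that $g/\lambda_1\to0$ as $D/R\to\infty$. For $t\le1/2$, the domain $\Omega$ contains two translates of $(1-t)\Omega$ which differ by a vector of length $tD$. Their ground states satisfy $\q\le Ct\lambda_1$. By \eqref{gap}, their scalar product is at most $1/2$ if $tD=C_0g^{-1/2}$ with $C_0$ large. Therefore either $g\le4C_0^2D^{-2}$ or $g\le C\lambda_1g^{-1/2}/D$. For convex domains $\lambda_1$ is comparable to $R^{-2}$. In both cases we get $g/\lambda_1\le C(R/D)^{2/3}$; compare \cite{b2}.

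Now take a sequence of domains with $D/R\to\infty$. Let $\kappa_1\le\dots\le\kappa_n$ be the eigenvalues of $J$. By Theorem \ref{t2}, $\kappa_1/g$ is bounded, while $\kappa_n/g\ge\lambda_1/(ng)\to\infty$. Along a subsequence, there is $k\in[1,n-1]$ such that $\kappa_k/g$ is bounded and $\kappa_{k+1}/g\to\infty$. Apply Theorem \ref{t3} (ii) to the span of the first $k$ eigenvectors. It gives $(\lambda_1-\mu^*)/g\to0$, which proves the first assertion. The second follows from Theorem \ref{t1} and the inequality $g\le4J[e]$.
\end{proof}

\end{document}
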